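\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\T{\mathbb T}
\let\pa=\partial
\let\om=\omega
\let\al=\alpha

\begin{document}

\title{Generic failure of nonlinear inviscid damping in a finite channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the decay predicted by the linear theory of inviscid damping is false for the 2-D Euler equations in a periodic channel once the vorticity varies along a wall. For every smooth solution whose vorticity has a strict sign and is not constant on a wall, the $H^m_xL^2_y$ norm of the vertical velocity is not integrable in time for some $m$, and the Orr rates fail in $L^\infty$ with four horizontal derivatives. This covers an open and dense set of small perturbations of every strictly monotone shear flow, analytic perturbations of the Couette flow included. For non-monotone flows the same holds unless interior fluid is carried to the wall. We also prove that a solution which is damped in a weaker norm cannot scatter, and that its limit selects the smallest value of the initial wall shear. The mechanism is a concentration of the fluid particles on the wall, which we detect by an approximate form of Benney's conservation laws.
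\end{abstract}

\maketitle

\section{Introduction}

We study smooth solutions of the 2-D Euler equations in the channel $\T\times[0,1]$, where $\T=\mathbb R/2\pi\mathbb Z$:
\begin{equation}\label{euler}
\left\{
\begin{array}{l}
\pa_tV+V\cdot\nabla V+\nabla p=0,\qquad \nabla\cdot V=0,\\
V^2|_{y=0}=V^2|_{y=1}=0,\qquad V|_{t=0}=V_0.
\end{array}\right.
\end{equation}
They exist for all time, and the vorticity $\om=\pa_xV^2-\pa_yV^1$ is transported by the flow. Every shear flow $(U(y),0)$ is a steady solution.

Orr \cite{Orr} found that linearized perturbations of the Couette flow $U(y)=y$ decay, although there is no dissipation. Wei, Zhang and Zhao extended this inviscid damping to spectrally stable monotone flows \cite{WZZ1}, and to symmetric flows with a stationary streamline such as the Poiseuille flow \cite{WZZ2}. See \cite{Zil,IIJ,BCJ} for related linear results. In these works the perturbation need not vanish on the walls. Its non-shear part decays at the Orr rates, $t^{-1}$ for $V^1$ and $t^{-2}$ for $V^2$, and the vorticity scatters, that is, it converges in a frame moving with the shear. Since the linearized equation commutes with $\pa_x$, smooth data give
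\begin{equation}\label{linear}
\|\pa_x^mV^2(t)\|_{L^2}\le C_m(1+t)^{-2}\qquad\text{for every } m\ge0 .
\end{equation}
The nonlinear problem in a finite channel was singled out in \cite{WZZ2} as a challenge, already for the Couette flow.

Bedrossian and Masmoudi \cite{BM} proved nonlinear damping near the Couette flow on $\T\times\mathbb R$ for Gevrey perturbations. In the channel, Ionescu and Jia \cite{IJ1,IJ2} and Masmoudi and Zhao \cite{MZ} treated the Couette flow and a class of monotone flows, for perturbations whose vorticity is supported away from the walls. Very recently He, Iyer and Zhao \cite{HIZ} allowed Gevrey perturbations of the Couette flow which vanish to infinite order on the walls. All these theorems give uniform bounds on every horizontal derivative. By interpolation they contain \eqref{linear}, up to an arbitrarily small loss in the exponent. On the negative side, Lin and Zeng \cite{LZ} constructed non-shear steady states which are $H^s$ close to the Couette flow in vorticity for $s<\frac32$. Deng and Masmoudi \cite{DM} constructed echo cascades in classes rougher than Gevrey 2.

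For very smooth data, the remaining issue is the wall. Zillinger \cite{Zil} showed that nonzero wall vorticity can destroy the $H^2$ bound of the linear profile, and he obtained a conditional nonlinear obstruction of the same kind. This led Ionescu and Jia \cite{IJ1} to expect that some vanishing on the walls is needed for scattering. The effect found in \cite{Zil} concerns normal derivatives of the vorticity, and it leaves \eqref{linear} intact. Whether a finite order of vanishing causes a nonlinear instability is listed as open in \cite{HIZ}.

The goal of this paper is to show that, for generic data, the decay estimate itself is false. Let
\[
S(x)=-\om_0(x,0)=\pa_yV^1_0(x,0),\qquad S_-=\min S,\qquad S_+=\max S
\]
be the initial wall shear and its extreme values. We consider the solutions which satisfy
\begin{equation}\tag{W}
\begin{gathered}
0<S_-<S_+,\quad\text{and there are } h,\sigma\in(0,1),\ t_0\ge0\text{ such that}\\
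-\om(t,x,y)\ge2\sigma\quad\text{for }0\le y\le h,\ t\ge t_0 .
\end{gathered}
\end{equation}
The second line is automatic if $\om_0<0$ in the closed channel. The sign and the choice of the wall are irrelevant, because \eqref{euler} is invariant under reflections. No smallness and no spectral condition is assumed.

\begin{theorem}\label{thm:main}
Let $V$ be a smooth solution of \eqref{euler} which satisfies {\rm(W)}. Then it holds that
\begin{itemize}
\item[1.] for every integer $m\ge 250\,S_+/(S_+-S_-)$,
\[
\int_0^\infty\|\pa_x^mV^2(t)\|_{L^2}\,dt=\infty;
\]
\item[2.] the Orr rates fail with four horizontal derivatives:
\[
\limsup_{t\to\infty}\Big(t\,\|\pa_x^4V^1(t)\|_{L^\infty}+t^2\|\pa_x^4V^2(t)\|_{L^\infty}\Big)=\infty .
\]
\end{itemize}
\end{theorem}

Theorem \ref{thm:main} leaves room for damping in weaker norms. Our second result shows that such a damping would look very different from the linear one.

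\begin{theorem}\label{thm:limit}
Let $V$ be a smooth solution of \eqref{euler} which satisfies {\rm(W)} and
\begin{equation}\label{weak}
\int_0^\infty\|\pa_x^{10}V^2(t)\|_{L^2}\,dt<\infty .
\end{equation}
Then $V(t)$ converges uniformly to a Lipschitz shear flow $(U_\infty,0)$, and it holds that
\begin{itemize}
\item[1.] if $U_\infty$ is differentiable at $0$, then $U_\infty'(0)=S_-$; if the set $\{S=S_-\}$ has measure zero, then $U_\infty$ is not $C^{1,\kappa}$ near $0$ for any $\kappa>0$;
\item[2.] there are no times $t_n\to\infty$ and continuous functions $\Theta_n(y)$ for which $\om(t_n,x+\Theta_n(y),y)$ converges uniformly;
\item[3.] for every $\nu<(S_+-S_-)/(2S_-)$ and all large $t$,
\[
\sup_{0\le s\le t}\|\pa_x\om(s)\|_{L^\infty}\ge t^\nu;
\]
\item[4.] $\limsup_{t\to\infty}t\,\|\pa_x^2V^1(t)\|_{L^\infty}=\infty$.
\end{itemize}
\end{theorem}

Near a shear flow, these results take the following form.

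\begin{corollary}\label{cor}
Let $U$ be smooth with $U'(0)>0$. Let $\om_0=-U'+\om_{in}$, where $\om_{in}$ is smooth and is not constant on $y=0$.
\begin{itemize}
\item[1.] If $\|\om_{in}\|_{L^\infty}<\min U'$, then both conclusions of Theorem \ref{thm:main} hold.
\item[2.] There is $c_0=c_0(U)>0$ with the following property. If $\|\om_{in}\|_{L^\infty}\le c_0$, then either both conclusions of Theorem \ref{thm:main} hold, or $\int_0^\infty\|V^2\|_{L^\infty}dt>c_0$.
\item[3.] If $\|\om_{in}\|_{L^\infty}<U'(0)$, then the solution cannot both satisfy \eqref{weak} and scatter. Here scattering means that $\om(t,x+\Theta(t,y),y)$ converges uniformly as $t\to\infty$ for some continuous $\Theta$.
\end{itemize}
\end{corollary}

Several comments are in order.

\begin{itemize}
\item[1.] The condition that $\om_{in}$ is not constant on a wall is open and dense in the smooth, Gevrey and analytic classes. For instance, Theorem \ref{thm:main} applies to $\om_0=-1+\varepsilon\cos x$ for every $0<\varepsilon<1$. The conclusions concern each individual solution as $t\to\infty$, and they allow arbitrary constants in the estimates which they rule out.

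\item[2.] Parts 2 and 3 of Corollary \ref{cor} apply to the Poiseuille flow and to all smooth flows considered in \cite{WZZ2}. In part 2, both alternatives contradict the linear theory, because $c_0$ does not depend on the size of the perturbation. We do not remove the second alternative. The second line of (W) can fail only if particles starting at a fixed distance from the wall come arbitrarily close to it.

\item[3.] We do not decide whether $\|V^2(t)\|_{L^2}$ itself decays, nor whether any solution satisfies both (W) and \eqref{weak}. Interpolation in Theorem \ref{thm:main} gives the following alternative. Either $\|V^2(t)\|_{L^2}$ is not $O(t^{-1-\delta})$ for any $\delta>0$, or for every $N$ some horizontal derivative of $V^2$ is not $O(t^N)$ in $L^2$.

\item[4.] In the linear theory the mean shear does not change. By part 1 of Theorem \ref{thm:limit}, its value on the wall would change at first order. For $\om_0=-1+\varepsilon\cos x$ it would be $1-\varepsilon$, and the limiting vorticity could not be H\"older continuous.

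\item[5.] Our argument says nothing about data which are constant on both walls. Thus it answers the question of \cite{HIZ} for vanishing of order zero, and it is consistent with \cite{IJ1,IJ2,MZ,HIZ}.
\end{itemize}

\section{A new dynamical phenomenon: concentration on the wall}

This section is heuristic and is not used in the proofs. Write $V=(u,w)$, and let $v(t,x)=u(t,x,0)$ be the slip velocity. Let $X(t,\al)$ be the position of the wall particle starting from $\al$, and let $J=\pa_\al X$. Then
\begin{equation}\label{wallflow}
\pa_tJ=v_x(t,X)J,\qquad \int_\T J\,d\al=2\pi,\qquad \om(t,X(t,\al),0)=-S(\al).
\end{equation}

Take the linearized solution $-\om=1+\varepsilon s(x-ty)$ near the Couette flow, where $s$ has mean zero. For large $t$ we have $u_y\approx-\om$, and therefore
\[
u-y\approx-\frac{\varepsilon}{t}(\pa_x^{-1}s)(x-ty),\qquad v_x\approx-\frac{\varepsilon s(x)}{t}.
\]
The strain on the wall is thus not integrable in time. It compresses the wall where the shear is above its mean, and stretches it elsewhere. If this relation persists, then \eqref{wallflow} gives
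\begin{equation}\label{gibbs}
J(t,\al)\approx\frac{2\pi\,t^{-S(\al)}}{\int_\T t^{-S(\al')}\,d\al'} .
\end{equation}
So the particles with the smallest shear take over the wall, and all other particles are squeezed into spikes of width $t^{-(S-S_-)}$. Each horizontal derivative then costs a small power of $t$. This explains why the number of derivatives in part 1 of Theorem \ref{thm:main} is of order $1/(S_+-S_-)$.

A wall is known to help the growth of the vorticity gradient; see \cite{MSY} for linear growth and \cite{KS} for growth at a hyperbolic point. In the present situation the flow has no hyperbolic point in the limit. The compression is produced by the inviscid damping itself.

\section{Outline and key ideas of the proof}

The formula \eqref{gibbs} becomes visible only at times $t\sim e^{1/\varepsilon}$. No perturbative description of the solution is available there. We therefore assume that the solution is damped, and we look for exact constraints.

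The key quantity is
\[
Z(t,x,c)=\int_0^1\frac{\chi(y)}{u(t,x,y)-c}\,dy,\qquad c<v(t,x),
\]
where $\chi$ is a cutoff near the wall. For a level $\zeta\ge1$ we define $\eta(t,x;\zeta)>0$ by $Z(t,x,v-\eta)=\zeta$. We shall prove that
\begin{equation}\label{law}
\pa_t\eta+\pa_x\Big(v\eta-\frac{\eta^2}2\Big)=r\eta ,
\end{equation}
where $\sup_x|r|$ is integrable in time, uniformly in $\zeta$. For the long wave equations, in which the pressure does not depend on $y$, a construction of this kind generates the conservation laws of Benney \cite{Ben}; see Miura \cite{Miu} and Zakharov \cite{Zak}. Our observation is that damping of $V^2$ is what makes it valid for the full Euler equations near a wall.

Initially $\eta$ is comparable to $e^{-S(x)\zeta}$. For large $\zeta$ it is thus exponentially non-uniform along the wall, while the error in \eqref{law} changes it only by a bounded factor. This has three consequences.
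\begin{itemize}
\item The mass $\int\eta\,dx$ is almost conserved, which determines the limiting shear (section 7).
\item The equation \eqref{law} is of Burgers type, yet its solutions stay smooth for all $\zeta$. Hence the mass has to pass every wall particle. We prove this with an interaction functional in the spirit of Glimm \cite{Gli} and Bony \cite{Bon}. The mass can pass a particle with $S>S_-$ only if the wall is strongly compressed there (section 6).
\item Such a compression is incompatible with the horizontal regularity of the velocity (sections 7 and 8).
\end{itemize}

\section{Estimates of the velocity and the pressure}

We denote by $\bar f$ the mean of $f$ in $x$, by $f_k(y)$ its Fourier coefficients, and we put $\tilde f=f-\bar f$. Then $\bar w=0$, $\bar u_y=-\bar\om$, and
\[
w=\psi_x,\qquad \tilde u=-\psi_y,\qquad \Delta\psi=\tilde\om,\qquad \psi|_{y=0,1}=0 .
\]
The norms $\|\om\|_{L^\infty}$ and $\|V\|_{L^2}$ are conserved. In particular $\tilde u$ is bounded uniformly in time. The constant $C$ may depend on the solution, but never on $t$, $T$, $x$ or $\zeta$. We write $A\asymp B$ if $C^{-1}B\le A\le CB$.

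We set
\[
E(t)=\|\pa_x^4w(t)\|_{L^2}+\sup_x\|\pa_x^4u(t,x,\cdot)\|_{L^4_y}^2 ,
\]
and we introduce the damping condition
\begin{equation}\tag{D}
\int_0^\infty E(t)\,dt<\infty,\qquad \lim_{t\to\infty}\big(\|\tilde u(t)\|_{L^\infty}+\|w_{xx}(t)\|_{L^\infty}\big)=0 .
\end{equation}
A function with zero mean in $x$ is controlled by its horizontal derivatives. We use this fact without further mention. For example, (D) holds if the $\limsup$ in part 2 of Theorem \ref{thm:main} is finite.

\begin{lemma}\label{lem:vel}
Let $m\ge10$ and assume that $e(t)=\|\pa_x^mw(t)\|_{L^2}$ is integrable on $(0,\infty)$. Then {\rm(D)} holds. Moreover, $\sup_t\|\pa_x^nu(t)\|_{L^\infty}<\infty$ if $n\ge1$ and $5n+5\le m$.
\end{lemma}

\begin{proof}
For $k\ne0$ we have $\psi_k''-k^2\psi_k=\om_k$ and $\psi_k(0)=\psi_k(1)=0$. The maximum principle gives $k^2\|\psi_k\|_{L^\infty}\le\|\om_k\|_{L^\infty}$, so that $\|\psi_k''\|_{L^\infty}\le C$. The Gagliardo--Nirenberg inequalities on $[0,1]$ then yield
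\begin{equation}\label{GN}
\|\psi_k'\|_{L^4}\le C\|\psi_k\|_{L^2}^{\frac12},\qquad
\|\psi_k'\|_{L^\infty}\le C\|\psi_k\|_{L^2}^{\frac25},\qquad
\|\psi_k\|_{L^\infty}\le C\|\psi_k\|_{L^2}^{\frac45}.
\end{equation}
Since $\|\psi_k\|_{L^2}\le|k|^{-m-1}e$, the first inequality gives
\[
\sup_x\|\pa_x^4u\|_{L^4_y}\le Ce^{\frac12}\sum_{k\ne0}|k|^{4-\frac{m+1}2}\le Ce^{\frac12}.
\]
Thus $E\le Ce$.

Testing the equation $\pa_t\om=-\nabla\cdot(V\om)$ with $\pa_t\psi$, we get $\|\nabla\pa_t\psi\|_{L^2}\le\|V\om\|_{L^2}\le C$. Hence $t\mapsto\|\psi_k(t)\|_{L^2}$ is Lipschitz, uniformly in $k$. It follows that
\[
\|\psi_k(t)\|_{L^2}^2\le C\int_t^\infty\|\psi_k(s)\|_{L^2}\,ds\le C|k|^{-m-1}\delta(t),\qquad \delta(t)=\int_t^\infty e(s)\,ds .
\]
By the last two inequalities in \eqref{GN},
\[
\|w_{xx}\|_{L^\infty}\le C\delta^{\frac25}\sum_{k\ne0}|k|^{3-\frac{2(m+1)}5},\qquad
\|\pa_x^n\tilde u\|_{L^\infty}\le C\delta^{\frac15}\sum_{k\ne0}|k|^{n-\frac{m+1}5}.
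\]
Both series converge for $m\ge10$ and $0\le n\le(m-5)/5$. Since $\delta(t)\to0$, the lemma follows.
\end{proof}

The next lemma measures how far the pressure is from being independent of $y$.

\begin{lemma}\label{lem:pressure}
It holds that $|p_x(t,x,y)-p_x(t,x,0)|\le CE(t)\,y^{3/2}$.
\end{lemma}

\begin{proof}
We have $\Delta p=-2(u_x^2+u_yw_x)$, and $p_y=0$ on the walls. Using $w_y=-u_x$, we write
\[
\Delta p=\pa_yA+B,\qquad A=-2\tilde uw_x,\qquad B=-2\big(\bar u_yw_x+u_x^2+\tilde uu_{xx}\big).
\]
Note that $A=0$ on the walls. Let $N=\sup_x\|\pa_x^4u\|_{L^4_y}$, so that $N^2\le E$. For $0\le j\le4$ we have $\sup_x\|\pa_x^j\tilde u\|_{L^4_y}\le CN$. By H\"older's inequality and $w_y=-u_x$,
\begin{equation}\label{holder}
\int_0^y|\pa_x^j\tilde u|\,dy'\le CNy^{\frac34}\quad(j\le4),\qquad |\pa_x^jw|\le CNy^{\frac34}\quad(j\le3).
\end{equation}
As $\bar u_y$ and $\tilde u$ are bounded, the Leibniz rule gives
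\[
\|\pa_x^3A\|_{L^2}+\|\pa_x^2B\|_{L^2}\le C\big(\|\pa_x^4w\|_{L^2}+N^2\big)\le CE .
\]
The energy estimate for the Neumann problem gives $k^2\|p_k\|_{L^2}\le C(|k|\|A_k\|_{L^2}+\|B_k\|_{L^2})$ for $k\ne0$. Hence $\|\pa_x^4p\|_{L^2}\le CE$, and the Sobolev inequality in $x$ shows that $\sup_x\|B_x-p_{xxx}\|_{L^2_y}\le CE$. Finally,
\[
p_{xy}(x,y)=A_x(x,y)+\int_0^y(B_x-p_{xxx})(x,y')\,dy' .
\]
The integral is bounded by $CEy^{1/2}$. By \eqref{holder} we have $\int_0^y|A_x|\,dy'\le CN^2y^{3/2}$. One more integration in $y$ proves the lemma.
\end{proof}

\section{The almost conservation law}

In sections 5, 6 and 7 we assume (W) and (D). Since $u_y=-\om+w_x$ and $\|w_x\|_{L^\infty}\to0$, we may move the origin of time and suppose that
\begin{equation}\label{shear}
|u_y|\le C,\qquad \sigma y\le u(t,x,y)-v(t,x)\le Cy\quad\text{for } 0\le y\le h,\ t\ge0 .
\end{equation}
This change composes $S$ with a diffeomorphism of $\T$, which affects none of our statements. We keep the notation $X$, $J$ of \eqref{wallflow}, with the new origin of time.

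Fix a smooth function $0\le\chi\le1$ with $\chi=1$ on $[0,h/2]$ and $\chi=0$ on $[h,1]$. For $c<v(t,x)$ let
\[
Z(t,x,c)=\int_0^h\frac{\chi(y)}{u(t,x,y)-c}\,dy .
\]
By \eqref{shear}, $Z$ is smooth, $Z_c>0$, and $Z$ increases from $0$ to $\infty$ as $c$ increases from $-\infty$ to $v$. Hence for every $\zeta\ge1$ there is a unique smooth function $\eta=\eta(t,x;\zeta)>0$ such that
\begin{equation}\label{def:eta}
\int_0^h\frac{\chi(y)}{u-v+\eta}\,dy=\zeta .
\end{equation}
We also introduce
\[
M(\zeta)=\int_\T e^{-S(x)\zeta}\,dx .
\]
This function is continuous and decreasing, and it satisfies
\begin{equation}\label{M}
M(\zeta)\le2\pi e^{-S_-\zeta},\qquad \log M(\zeta)=-(S_-+o(1))\zeta\quad\text{as }\zeta\to\infty .
\end{equation}

\begin{lemma}\label{lem:eta}
For $\zeta\ge1$ it holds that
\begin{itemize}
\item[1.] $\eta\le1$, $\eta Z_c(t,x,v-\eta)\asymp1$, and $\sigma\le-\pa_\zeta\log\eta\le C$;
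\item[2.] $\eta(0,x;\zeta)\asymp e^{-S(x)\zeta}$;
\item[3.] if $0<\gamma\le1$ and $|u_x-v_x|\le Ly^{1-\gamma}$ for $y\le h$ at some time, then at that time
\[
|\eta_x|\le C_\gamma L\eta^{1-\gamma},\qquad
\max_x\eta\le C_\gamma\Big(\|\eta\|_{L^1_x}+\big(L\|\eta\|_{L^1_x}\big)^{\frac1{1+\gamma}}\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{def:eta} we have $\zeta\le1/\eta$, so $\eta\le1$. By \eqref{shear},
\[
C^{-1}\le\int_0^{h/2}\frac{\eta\,dy}{(Cy+\eta)^2}\le\eta Z_c\le\int_0^\infty\frac{\eta\,dy}{(\sigma y+\eta)^2}=\frac1\sigma .
\]
Differentiating \eqref{def:eta} in $\zeta$ gives $-\pa_\zeta\log\eta=(\eta Z_c)^{-1}$. This proves part 1.

At $t=0$ we have $u-v=S(x)y+O(y^2)$. Hence $(u-v+\eta)^{-1}-(Sy+\eta)^{-1}$ is bounded, and \eqref{def:eta} becomes $\zeta=S^{-1}\log(1/\eta)+O(1)$. This proves part 2.

Differentiating \eqref{def:eta} in $x$, we find
\[
|\eta_x|\le\frac1{Z_c}\int_0^h\frac{|u_x-v_x|}{(u-v+\eta)^2}\,dy\le CL\eta\int_0^\infty\frac{y^{1-\gamma}}{(y+\eta)^2}\,dy\le C_\gamma L\eta^{1-\gamma}.
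\]
Thus $\eta^\gamma$ is Lipschitz with constant $C_\gamma L$. If $\eta_*=\max_x\eta$, then $\eta\ge2^{-1/\gamma}\eta_*$ on an interval of length $\min\{1,\eta_*^\gamma/(C_\gamma L)\}$. Integrating over this interval gives the last inequality.
\end{proof}

The assumption of part 3 follows from horizontal regularity. Indeed, the Landau--Kolmogorov inequality $\|f'\|_{L^\infty}\le C_n\|f\|_{L^\infty}^{1-1/n}\|f^{(n)}\|_{L^\infty}^{1/n}$ on $\T$, applied to $f=u(t,\cdot,y)-v(t,\cdot)$, gives
\begin{equation}\label{LK}
|u_x-v_x|\le C_n\|\pa_x^nu(t)\|_{L^\infty}^{\frac1n}\,y^{1-\frac1n}\qquad(n\ge1).
\end{equation}

\begin{proposition}\label{prop:law}
The function $\eta$ solves \eqref{law} with $|r(t,x;\zeta)|\le CE(t)$.
\end{proposition}

\begin{proof}
Let $P=p|_{y=0}$. For a constant $c<v$, the equations $u_t+uu_x+wu_y+p_x=0$ and $u_x+w_y=0$ give
\[
(\pa_t+c\,\pa_x)\frac1{u-c}=\frac{(u-c)u_x+wu_y+p_x}{(u-c)^2}=-\pa_y\Big(\frac w{u-c}\Big)+\frac{p_x}{(u-c)^2}.
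\]
We multiply by $\chi$ and integrate in $y$. Since $w|_{y=0}=0$ and $\chi(h)=0$, we obtain
\[
Z_t+cZ_x-P_xZ_c=R,\qquad R=\int_0^h\frac{\chi'w}{u-c}\,dy+\int_0^h\chi\,\frac{p_x-P_x}{(u-c)^2}\,dy .
\]
Here $u-c\ge\sigma y$, and $\chi'$ vanishes on $[0,h/2]$. So Lemma \ref{lem:pressure} gives
\[
|R|\le C\sup_x\|w\|_{L^2_y}+CE\int_0^hy^{-\frac12}\,dy\le CE ,
\]
uniformly in $c$.

Now let $c(t,x)=v-\eta$. Differentiating $Z(t,x,c(t,x))=\zeta$ gives $Z_t=-Z_cc_t$ and $Z_x=-Z_cc_x$. Therefore
\[
c_t+cc_x+P_x=-R/Z_c .
\]
On the wall we have $v_t+vv_x+P_x=0$. Subtracting the two equations, we get \eqref{law} with $r=R/(\eta Z_c)$. By Lemma \ref{lem:eta}, $|r|\le CE$.
\end{proof}

We draw two consequences. First, integrating \eqref{law} in $x$ and using (D) and Lemma \ref{lem:eta}, we get
\begin{equation}\label{mass}
\int_\T\eta(t,x;\zeta)\,dx\asymp M(\zeta)\qquad\text{for all } t\ge0,\ \zeta\ge1 .
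\end{equation}
Second, let $\mu(t,\al;\zeta)=J(t,\al)\,\eta(t,X(t,\al);\zeta)$ be the density of $\eta\,dx$ with respect to the label $\al$. By \eqref{wallflow} and \eqref{law},
\begin{equation}\label{mu}
\pa_t\mu=\frac12\pa_\al\big[\eta(t,X)^2\big]+r\mu=(\eta_x+r)\mu .
\end{equation}
Hence, for every $\al$, $t$ and $\zeta$,
\begin{equation}\label{transport}
\big|\log\mu(t,\al;\zeta)+S(\al)\zeta\big|\le C+\int_0^t\big|\eta_x(s,X(s,\al);\zeta)\big|\,ds .
\end{equation}

\section{Compression of the wall}

By \eqref{mu}, the flux of $\eta$ past a wall particle is $\eta^2/2$. We first show that no particle can block this flux for a long time.

\begin{lemma}\label{lem:flux}
There is $C_1>0$ such that for all $\beta\in\T$, $\zeta\ge1$ and $T\ge C_1/M(\zeta)$,
\[
\frac1T\int_0^T\eta(t,X(t,\beta);\zeta)^2\,dt\ge C^{-1}M(\zeta)^2 .
\]
\end{lemma}

\begin{proof}
Let $\eta_1,\mu_1$ correspond to the level $\zeta$, and $\eta_2,\mu_2$ to the level $\zeta+1$. We regard them all as functions of $(t,\al)$, and we write $M=M(\zeta)$. By Lemma \ref{lem:eta},
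\begin{equation}\label{two}
C^{-1}\eta_1\le\eta_2\le e^{-\sigma}\eta_1 .
\end{equation}
We introduce
\[
I(t)=\int_\beta^{\beta+2\pi}\mu_1(t,\al)\int_\beta^\al\mu_2(t,\al')\,d\al'\,d\al .
\]
By \eqref{mass} we have $0\le I\le CM^2$. Using \eqref{mu} and integrating by parts, we find
\begin{align*}
I'(t)={}&-\frac12\int_\T\big(\eta_1^2\mu_2-\eta_2^2\mu_1\big)\,d\al+\frac12\eta_1(t,\beta)^2\int_\T\mu_2\,d\al\\
&-\frac12\eta_2(t,\beta)^2\int_\T\mu_1\,d\al+O\big(E(t)M^2\big).
\end{align*}
By \eqref{two}, H\"older's inequality and \eqref{mass},
\[
\int_\T\big(\eta_1^2\mu_2-\eta_2^2\mu_1\big)\,d\al=\int_\T\eta_1\eta_2(\eta_1-\eta_2)J\,d\al\ge C^{-1}\int_\T\eta_1^3J\,d\al\ge C^{-1}M^3 .
\]
Integrating in time and using (D), we obtain
\[
TM^3\le CM^2+CM\int_0^T\eta_1(t,\beta)^2\,dt .
\]
The first term on the right is absorbed if $TM\ge C_1$ and $C_1$ is large.
\end{proof}

\begin{proposition}\label{prop:comp}
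Let $\beta\in\T$, $1<\theta<S(\beta)/S_-$ and $0<\gamma<1$. There is $C$ such that the following holds for all large $T$. If $K,L\ge1$ satisfy
\[
J(t,\beta)\ge K^{-1},\qquad |u_x-v_x|\le Ly^{1-\gamma}\qquad\text{for } t\le T,\ y\le h,
\]
then $KL\ge C^{-1}T^{\theta(1-\gamma)-1}$.
\end{proposition}

\begin{proof}
Choose $\zeta$ with $M(\zeta)=C_1/T$. By \eqref{M}, we have $e^{-S(\beta)\zeta}\le T^{-\theta}$ for large $T$. We evaluate $\eta$ and $\eta_x$ at $X(t,\beta)$, and we put
\[
\delta=KL\,T^{1-\theta(1-\gamma)},\qquad G(t)=\int_0^t|\eta_x|\,ds .
\]
As long as $G(t)\le1$ and $t\le T$, \eqref{transport} gives
\begin{equation}\label{small}
\eta=\mu/J\le CKT^{-\theta}.
\end{equation}
Part 3 of Lemma \ref{lem:eta} then gives $G(t)\le CLT(KT^{-\theta})^{1-\gamma}\le C\delta$. Suppose that $C\delta\le\frac12$. By continuity, \eqref{small} holds on all of $[0,T]$, and so $\eta\le C\delta/T$ there. Lemma \ref{lem:flux} now forces $\delta\ge C^{-1}$. In either case $\delta$ is bounded from below.
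\end{proof}

\section{The limiting shear flow and the failure of scattering}

In this section we prove Theorem \ref{thm:limit}. By Lemma \ref{lem:vel}, \eqref{weak} implies (D). We use only (W) and (D).

\subsection{The limiting shear flow}
The mean of the horizontal momentum equation reads $\pa_t\bar u=\overline{w\om}$. Hence $\|\pa_t\bar u\|_{L^2}\le CE$, and $\bar u$ converges in $L^2$. Since $\bar u$ is uniformly Lipschitz, it converges uniformly to a Lipschitz function $U_\infty$. By (D), $V$ converges uniformly to $(U_\infty,0)$. The bounds \eqref{shear} hold for $U_\infty$ as well.

For fixed $\zeta$, it follows that $\eta(t,\cdot\,;\zeta)$ converges uniformly to the number $\eta_\infty(\zeta)$ defined by
\begin{equation}\label{etainf}
\int_0^h\frac{\chi(y)}{U_\infty(y)-U_\infty(0)+\eta_\infty}\,dy=\zeta .
\end{equation}
By \eqref{mass},
\begin{equation}\label{select}
\eta_\infty(\zeta)\asymp M(\zeta).
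\end{equation}
If $U_\infty$ is differentiable at $0$, then $U_\infty'(0)\ge\sigma$, and \eqref{etainf} gives
\[
\log\eta_\infty=-(U_\infty'(0)+o(1))\zeta\qquad\text{as }\zeta\to\infty .
\]
Comparing with \eqref{M} and \eqref{select}, we get $U_\infty'(0)=S_-$.

Suppose that $U_\infty$ is $C^{1,\kappa}$ near $0$, where we may take $\kappa\le1$. Then
\[
\Big|\frac1{U_\infty(y)-U_\infty(0)+\eta_\infty}-\frac1{S_-y+\eta_\infty}\Big|\le Cy^{\kappa-1},
\]
and \eqref{etainf} gives $\eta_\infty\asymp e^{-S_-\zeta}$. By \eqref{select}, $\int_\T e^{-(S-S_-)\zeta}dx\ge C^{-1}$ for all $\zeta$. Letting $\zeta\to\infty$, we see that $\{S=S_-\}$ has positive measure. This proves part 1.

\subsection{Failure of scattering}
Suppose that $\om(t_n,x+\Theta_n(y),y)$ converges uniformly to $f$. Then $f$ is continuous and $\bar\om(t_n)\to\bar f$ uniformly. Hence $U_\infty$ is $C^1$ and $U_\infty'=-\bar f$. By \eqref{wallflow}, the continuous function $-f(\cdot,0)$ has minimum $S_-$ and maximum $S_+>S_-$. Its mean $U_\infty'(0)$ is therefore larger than $S_-$, which contradicts part 1. This proves part 2.

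\subsection{Growth of the horizontal derivative of the vorticity}
Let $\theta\in(1,S_+/S_-)$ and $\gamma\in(0,1)$. Choose $\beta$ with $S(\beta)>\theta S_-$ and $S'(\beta)\ne0$. Put $W=1+\sup_{t\le T}\|\om_x(t)\|_{L^\infty}$.

Differentiating the last identity of \eqref{wallflow} in $\al$, we get $J(t,\beta)\ge|S'(\beta)|/W$. Since $u_{xy}=-\om_x+w_{xx}$, we also have $|u_x-v_x|\le CWy\le CWy^{1-\gamma}$. Proposition \ref{prop:comp} gives
\[
W^2\ge C^{-1}T^{\theta(1-\gamma)-1}\qquad\text{for all large }T .
\]
Taking $\theta$ close to $S_+/S_-$ and $\gamma$ close to $0$ proves part 3.

\subsection{Failure of the Orr rate}\label{sec:orr}
Suppose that $\|u_{xx}(t)\|_{L^\infty}\le C/\tau$, where $\tau=1+t$. By \eqref{LK} with $n=1,2$ and part 3 of Lemma \ref{lem:eta},
\begin{equation}\label{harnack}
|\eta_x|\le C\tau^{-1},\qquad |\eta_x|\le C\tau^{-\frac12}\eta^{\frac12}.
\end{equation}
Let $T$ be large, and define $\zeta$ by $M(\zeta)=1/T$.

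For $t\le T$ and $\zeta'\ge\zeta$, \eqref{mass} and Lemma \ref{lem:eta} with $\gamma=\frac12$ give
\[
\max_x\eta(t,x;\zeta')\le C\tau^{-\frac13}T^{-\frac23}.
\]
Hence $|\eta_x|\le C\tau^{-2/3}T^{-1/3}$, and the integral in \eqref{transport} is bounded. We conclude that
\begin{equation}\label{linreg}
J(T,\al)\,\eta(T,X(T,\al);\zeta')\asymp e^{-S(\al)\zeta'}\qquad\text{for all }\al\in\T,\ \zeta'\ge\zeta .
\end{equation}

Next we bound $\eta$ from below. By part 1 of Lemma \ref{lem:eta} and \eqref{mass}, the mean of $\eta(T,\cdot\,;\zeta-\Lambda_0)$ is at least $C^{-1}e^{\sigma\Lambda_0}/T$. By \eqref{harnack}, its oscillation is at most $C/T$. We fix $\Lambda_0$ so large that $\eta(T,\cdot\,;\zeta-\Lambda_0)\ge1/T$. Using part 1 of Lemma \ref{lem:eta} again, we get
\begin{equation}\label{lower}
\eta(T,x;\zeta+\Lambda)\ge C^{-1}e^{-C\Lambda}/T\qquad\text{for all }x\in\T,\ \Lambda\ge0 .
\end{equation}

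Choose an interval $[\al_1,\al_2]$ on which $S>S_-$, and such that $S(\al_1)\ne S(\al_2)$. By \eqref{linreg}, \eqref{lower} and \eqref{M},
\[
J(T,\al)\le Ce^{-S(\al)\zeta}/M(\zeta)\longrightarrow0\qquad\text{as }T\to\infty,
\]
uniformly on this interval. Thus $X(T,\al_2)-X(T,\al_1)\to0$.

Finally, fix $\Lambda\ge1$ and consider
\[
\rho(x)=\log\frac{\eta(T,x;\zeta)}{\eta(T,x;\zeta+\Lambda)} .
\]
By \eqref{harnack} and \eqref{lower}, we have $|\rho'|\le C_\Lambda$ uniformly in $T$. By \eqref{linreg}, we have $|\rho(X(T,\al))-S(\al)\Lambda|\le C$, with $C$ independent of $\Lambda$ and $T$. Letting $T\to\infty$, we obtain
\[
|S(\al_1)-S(\al_2)|\,\Lambda\le C .
\]
This is false for large $\Lambda$. Part 4 follows, and the proof of Theorem \ref{thm:limit} is complete. \qed

\section{Failure of the decay estimates}

\subsection{Proof of part 2 of Theorem \ref{thm:main}}
If the $\limsup$ is finite, then (D) holds and $\|u_{xx}\|_{L^\infty}\le C/(1+t)$. This was excluded in section \ref{sec:orr}. \qed

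\subsection{Proof of part 1 of Theorem \ref{thm:main}}
Let $\theta_0=S_+/S_-$ and $q=S_+/(S_+-S_-)=\theta_0/(\theta_0-1)>1$. Let $n=\lfloor43q\rfloor+1$. Then
\begin{equation}\label{n}
5n+5\le250q\le m,\qquad \theta_0\Big(1-\frac1n\Big)-1>\frac{42\theta_0}n .
\end{equation}
Suppose that $\|\pa_x^mw\|_{L^2}$ is integrable. By Lemma \ref{lem:vel}, (D) holds and $\|\pa_x^ju\|_{L^\infty}\le C$ for $1\le j\le n$. Thus sections 5 and 6 apply, and \eqref{LK} gives
\begin{equation}\label{reg}
|u_x-v_x|\le Cy^{1-\frac1n}.
\end{equation}
We show that the wall cannot be compressed as much as Proposition \ref{prop:comp} requires.

\medskip
{\bf Step 1.} Polynomial bounds on $J$.

Let $T$ be large, and define $\zeta$ by $e^{-S_-\zeta}=T^{-2}$. By \eqref{reg}, \eqref{mass} and Lemma \ref{lem:eta} with $\gamma=1/n\le1/3$,
\[
|\eta_x|\le C\,M(\zeta)^{\frac{1-\gamma}{1+\gamma}}\le C/T .
\]
Hence \eqref{transport} and $\eta\le1$ give
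\[
J(t,\al)\ge\mu(t,\al;\zeta)\ge C^{-1}e^{-S_+\zeta}=C^{-1}T^{-2\theta_0}\qquad\text{for }t\le T,\ \al\in\T .
\]

Since $\int_\T J\,d\al=2\pi$, the series $\sum_{j\ge1}j^{-2}J(j,\al)$ converges for almost every $\al$. As $v_x$ is bounded, $J$ changes by a bounded factor in unit time. So for almost every $\al$ we have $J(t,\al)\le C_\al(1+t)^2$.

By \eqref{n}, we can fix $\theta\in(1,\theta_0)$ with
\begin{equation}\label{theta}
\theta\Big(1-\frac1n\Big)-1>\frac{42\theta_0}n .
\end{equation}
The set where $S>\theta S_-$ and $S'\ne0$ is open and nonempty. We fix $\beta$ in this set such that $J(t,\beta)\le C(1+t)^2$. From now on we write $X(t)=X(t,\beta)$ and $J(t)=J(t,\beta)$. For all large $T$, with $H=T^{3\theta_0}\ge T$, we have
\begin{equation}\label{H}
H^{-1}\le J(t)\le H\qquad\text{for }0\le t\le T .
\end{equation}

\medskip
{\bf Step 2.} The vorticity near the particle $\beta$.

Let $\ell=H^{-8}$ and $\lambda=H^{-14}$. Consider a fluid trajectory $(X(t)+\xi(t),y(t))$ with $\xi(T)\in\{0,\ell\}$ and $0<y(T)\le\lambda$. By \eqref{shear}, \eqref{reg}, $|v_{xx}|\le C$ and $w=-\int_0^yu_x\,dy'$, we have
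\[
\xi'=v_x(t,X)\xi+O(\xi^2+y),\qquad y'=-v_x(t,X)y+O\big(y(|\xi|+y^{\frac12})\big).
\]
Using $J'=v_x(t,X)J$ and \eqref{H}, we deduce that
\[
\Big|\Big(\frac\xi J\Big)'\Big|\le CH(\xi^2+y),\qquad \big|(\log(Jy))'\big|\le C\big(|\xi|+y^{\frac12}\big).
\]
We integrate backward from $T$. As long as $|\xi|\le2H^{-6}$ and $y\le2H^{-12}$, the quantity $\xi/J$ changes by at most $CH^{-10}$, and $\log(Jy)$ changes by at most $CH^{-5}$. By \eqref{H}, this gives $|\xi|\le(1+o(1))H^{-6}$ and $y\le(1+o(1))H^{-12}$. So these bounds hold on all of $[0,T]$. Since $J(0)=1$,
\[
\xi(0)=\xi(T)/J(T)+O(H^{-10}),\qquad |\xi(T)/J(T)|\le H^{-7},\qquad y(0)\le2H^{-12}.
\]
The vorticity is constant along the trajectory. Expanding the initial vorticity at $(\beta,0)$, we get for $\xi\in\{0,\ell\}$ and $0<y\le\lambda$
\begin{equation}\label{local}
-\om(T,X(T)+\xi,y)=S(\beta)+S'(\beta)\frac\xi{J(T)}+O(H^{-10}).
\end{equation}

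\medskip
{\bf Step 3.} An improved lower bound on $J$.

We have $|w_x|\le y\|u_{xx}\|_{L^\infty}\le Cy$. Hence \eqref{local} also holds with $u_y=-\om+w_x$ in place of $-\om$. We integrate it over $0<y<\lambda$, and subtract the results for $\xi=\ell$ and $\xi=0$. With $g(x)=u(T,x,\lambda)-v(T,x)$, this gives
\[
g(X(T)+\ell)-g(X(T))=\lambda\Big(\frac{S'(\beta)\,\ell}{J(T)}+O(H^{-10})\Big).
\]
By \eqref{reg}, the left side is at most $C\ell\lambda^{1-1/n}$ in absolute value. Therefore
\[
\frac{|S'(\beta)|}{J(T)}\le C\lambda^{-\frac1n}+CH^{-2}\le CT^{\frac{42\theta_0}n}.
\]
This holds for all large $T$, with $\beta$ and $C$ fixed. Hence $J(t)\ge C^{-1}T^{-42\theta_0/n}$ for all $t\le T$.

\medskip
{\bf Step 4.} Conclusion.

We apply Proposition \ref{prop:comp} with $\gamma=1/n$, $L=C$ and $K=CT^{42\theta_0/n}$. It yields
\[
T^{\frac{42\theta_0}n}\ge C^{-1}T^{\theta(1-\frac1n)-1}\qquad\text{for all large }T,
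\]
which contradicts \eqref{theta}. The proof of Theorem \ref{thm:main} is complete. \qed

\subsection{Proof of Corollary \ref{cor}}
In part 1, we have $\om_0<0$ in the closed channel. Since $\om$ is transported, (W) holds.

For part 2, choose $c_0\in(0,\frac12)$ such that $U'\ge3c_0$ on $[0,2c_0]$. Suppose that $\int_0^\infty\|V^2\|_{L^\infty}dt\le c_0$. A particle which lies in $\{y\le c_0\}$ at some time has then started in $\{y\le2c_0\}$, where $-\om_0\ge2c_0$. So (W) holds with $h=\sigma=c_0$.

In part 3, we have $0<S_-<S_+$. Suppose that $\om(t,x+\Theta(t,y),y)$ converges uniformly to $f$. Then $f$ is continuous and $-f(\cdot,0)\ge S_-$. Hence $-\om\ge S_-/2$ in a fixed strip along the wall for all large $t$, and (W) holds. Part 2 of Theorem \ref{thm:limit} now excludes \eqref{weak}. \qed

\end{document}
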